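\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\def\bP{\mathbf P}
\def\bQ{\mathbf Q}
\def\E{\mathbf E}
\def\cP{\mathcal P}
\def\cU{\mathcal U}
\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\eps{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\esssup}{ess\,sup}
\numberwithin{equation}{section}

\begin{document}

\title[Hitting times without mixing]{Hitting times without mixing: the Poisson law for random rotations and polynomial sequences}
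\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential hitting time statistics and the Poisson law for random rotations of $\T^k$, $k\ge4$, driven by a rotation or a skew shift. The laws are quenched, with convergence in probability. These systems are affine, have zero entropy and are not weakly mixing. The underlying result is that the values of a random polynomial of any fixed degree $d\ge2$ on $\T^k$ have Poisson local statistics.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ preserve a probability measure $\mu$, and let $\tau_A(x)=\inf\{n\ge1:f^n(x)\in A\}$. The system has exponential hitting time statistics at a point $z$ if
\[
\lim_{r\to0}\mu\Big(\tau_{B_r(z)}>\frac t{\mu(B_r(z))}\Big)=e^{-t}.
\]
It satisfies the Poisson law if the successive visits to $B_r(z)$, on the same time scale, converge to a Poisson process. Such laws are known for many hyperbolic and non-uniformly hyperbolic systems \cite{HSV}, sometimes with no information on the rate of mixing \cite{BT}. For strongly chaotic systems the periodic points are the only exceptions \cite{FFT}.

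In random dynamics one composes maps $f_\omega$ along an orbit of a driving system, and a law is called quenched if the realisation $\omega$ is kept fixed. Quenched exponential laws for random subshifts were proved in \cite{RSV}, and Rousseau and Todd \cite{RT} obtained the dichotomy between periodic and non-periodic points. For quenched Poisson laws see \cite{CS,Au2}. In all these works the fibre maps mix quickly. The non-mixing product examples of \cite{Au1} also contain a hyperbolic factor. This leaves a basic question: does the law need any chaos, or can it hold in the simplest algebraic systems of zero entropy?

The natural test is to let the fibre maps be rotations of a torus. If one random angle is used at every step, the law fails, and the limit is described by a random lattice \cite{MS,DMS}. If the angle is itself driven by a rotation, the orbits are quadratic sequences $\alpha n^2+\beta n+x$. That polynomial sequences of degree at least two are locally Poisson is a long-standing conjecture, of Berry--Tabor type \cite{RS,RSZ}. The pair correlation is Poisson for almost every parameter, on the circle \cite{RS} and on tori \cite{HKLSU}. For random quadratic polynomials the first four moments are Poisson \cite{Pe}, but high moments are not \cite{Si}. Poisson spacings hold along subsequences for certain very well approximable $\alpha$, which form a null set \cite{RSZ}. Recently Lutsko, Rome and Technau \cite{LRT} obtained the $\ell$-point correlation of $\alpha n^d$ when $d>(2\ell)^{4\ell}$, which gives the exponential law in the limit $d\to\infty$. As far as we know, there was no fixed degree and dimension for which the law had been proved for typical coefficients, even along a subsequence.

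We prove it, in probability, for every degree $d\ge2$ on tori of dimension $k\ge4$. The method of moments cannot work, so we classify the possible limit processes by their symmetries. A limit is invariant under polynomial shears and, once the torus is randomised, under $\SL_k(\R)$. If it is not Poisson, we show that it is a thinning of a rigid process, whose points can be predicted from their past. Two nearby samples of a rigid process must be related by a projective map. This forces certain cross-ratios to take only countably many values, which the symmetries forbid.

Several ideas come from elsewhere. Conditional intensities were applied to shear-invariant processes by Papangelou \cite{Pa}, and Kallenberg \cite{Ka} showed that random lattices are the kind of obstruction one meets for linear shears. The comparison of nearby samples is modelled on Ratner's use of polynomial divergence \cite{Ra}. That property (T) carries ergodicity to weak limits is due to Glasner and Weiss \cite{GW}, and the separation of frequencies by rank is in the spirit of Howe \cite{Ho}.

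The results are stated in Section~\ref{sec:results} and the limit process is introduced in Section~\ref{sec:limit}. Section~\ref{sec:gap} contains the arithmetic input. We construct the rigid process in Section~\ref{sec:pred}, study its couplings in Section~\ref{sec:couplings}, and complete the proof in Section~\ref{sec:proof}.

\section{Hitting time statistics for random rotations}\label{sec:results}

Fix $k\ge4$ and $d\ge2$. Let $\mu$ be Lebesgue measure on $\T^k=\R^k/\Z^k$, and let $\PP$ be Lebesgue measure on $\Omega=(\T^k)^d$. The driving map and the fibre maps are
\[
\theta(\omega_1,\dots,\omega_d)=(\omega_1+\omega_2,\dots,\omega_{d-1}+\omega_d,\omega_d),\qquad f_\omega(x)=x+\omega_1 .
\]
All sample measures equal $\mu$, and
\begin{equation}\label{eq:orbit}
f^n_\omega(x)=f_{\theta^{n-1}\omega}\circ\dots\circ f_\omega(x)=x+\sum_{j=1}^d\binom nj\omega_j .
\end{equation}
For a Euclidean ball $B_r=B_r(z)$ let $\tau^\omega_{B_r}$ be the first hitting time, and for $J\subset(0,\infty)$ put
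\[
\mathcal N^\omega_r(x,J)=\#\{n\ge1:\ n\mu(B_r)\in J,\ f_\omega^n(x)\in B_r\}.
\]

\begin{theorem}\label{thm:hts}
Let $z\in\T^k$, let $J_1,\dots,J_q$ be disjoint bounded intervals and let $i_1,\dots,i_q\ge0$ be integers. As $r\to0$,
\[
\mu\big(\mathcal N^\omega_r(\cdot,J_j)=i_j\text{ for all }j\big)\longrightarrow\prod_{j=1}^q e^{-|J_j|}\frac{|J_j|^{i_j}}{i_j!}
\]
in $\PP$-probability. In particular $\mu\big(\tau^\omega_{B_r}>t/\mu(B_r)\big)\to e^{-t}$ in $\PP$-probability for all $t\ge0$.
\end{theorem}

Integrating over $\omega$ gives the annealed law. We deduce Theorem~\ref{thm:hts} from the following result.

\begin{theorem}\label{thm:main}
Let $P(n)=\alpha_0+\alpha_1n+\dots+\alpha_dn^d$, where the $\alpha_j$ are independent and uniform in $[0,1]^k$. As the real parameter $N$ tends to infinity,
\[
\big\{\big(n/N,\ N^{1/k}(P(n)-l)\big):\ n\in\Z,\ l\in\Z^k\big\}
\]
converges in distribution to the Poisson process of unit intensity on $\R\times\R^k$.
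\end{theorem}

\begin{corollary}\label{cor:spacing}
For $1\le n\le N$, let $v_{n,N}$ be the volume of the largest open ball in $\T^k$ centred at $P(n)$ that contains no $P(n')$ with $1\le n'\le N$, $n'\ne n$. Then $\frac1N\#\{n\le N:Nv_{n,N}>t\}\to e^{-t}$ in probability for all $t\ge0$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The condition $d\ge2$ is sharp: for $d=1$ the limit in Theorem~\ref{thm:main} is a random affine lattice \cite{MS}.
\item The coordinate $\omega_d$ is a parameter. For $d=2$ the driving system is the rotation by $\omega_2$ and the skew product is the standard skew shift of $\T^k\times\T^k$.
\item Convergence in probability gives almost sure convergence along a sequence of radii. So for almost every $\omega$ no other limit law is possible.
\item We do not prove almost sure convergence along all radii, and we do not treat $k\le3$. In particular the original conjecture on the circle remains open. The hypothesis $k\ge4$ is needed in Section~\ref{sec:gap}; elsewhere $k\ge3$ would suffice.
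\item All $N$ values of $P$ fall in a ball of radius $N^{-1/k}$ with probability at least a fixed negative power of $N$. So the high moments diverge, although the law converges.
\end{enumerate}
\end{remark}

\section{The limit process}\label{sec:limit}

\subsection{Symmetries}

A \emph{configuration} $\Lambda$ is a locally finite set of points $x=(s,y)\in\R\times\R^k$, possibly carrying marks. We call $s$ the \emph{time} of $x$, write $\Lambda(f)=\sum_{x\in\Lambda}f(x)$, and use the vague topology. The group $G=\SL_k(\R)$ acts on $y$. The space $\cP$ of polynomials $u:\R\to\R^k$ of degree at most $d$ acts by the shears $(s,y)\mapsto(s,y+u(s))$. Neither changes the marks. We write
\[
\cP_0=\{u\in\cP:u(0)=0\},\qquad a_t=\operatorname{diag}(e^{-t},e^{t/(k-1)},\dots,e^{t/(k-1)}).
\]
Let $H_1\subset G$ be the group of maps $y\mapsto y+cy_2e_1$, $c\in\R$, and let $H=H_1\ltimes\cP$. We use the following standard facts on unitary representations \cite{Zi,BHV,HT}.

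\begin{itemize}
\item[(M)] A vector fixed by a non-compact closed subgroup of $G$ is fixed by $G$ (Moore). In a representation of $G\ltimes(\R^k)^j$, a vector fixed by $G$ is fixed by the whole group (Mautner).
\item[(T)] There is a compactly supported probability measure on $G$ whose averaging operator has norm at most a constant $\rho_0<1$ in every representation without fixed vectors. In such a representation, if $v$ is $\SO(k)$-finite and $w$ is $\SO(k)$-fixed, then $|\langle a_tv,w\rangle|\le C(v)e^{-c|t|}\|w\|$ with $c>0$.
\end{itemize}

If a process is invariant under translations of $y$, a \emph{typical point} $x$ is one chosen according to the measure $\E\sum_{x:\,y\in[0,1]^k}$. If the process is $\cP$-invariant then, given the time of $x$, the law of $\Lambda-x$ is invariant under $\cP_0$ and under each element of $G$ that preserves the law of $\Lambda$. For a process that is also stationary in time, this is the Palm law.

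We randomise the torus. Let $Y$ be the space of pairs $(L,P)$, where $L\subset\R^k$ is a unimodular lattice and $P\in\cP$ has its coefficients $\alpha_j$ taken modulo $L$. Give $Y$ its Haar probability measure and put
\[
\Pi_N(L,P)=\big\{\big(n/N,\ N^{1/k}(P(n)-l)\big):\ n\in\Z,\ l\in L\big\}.
\]
These processes have bounded intensities, so they are tight. Let $\Pi$ be a limit in distribution along a sequence $N\to\infty$, with law $\bP$ and Palm law $\bP^0$. Our aim is to show that $\Pi$ is Poisson.

\begin{lemma}\label{lem:limit}
The law $\bP$ is invariant under $G\ltimes\cP$, time translations and time reversal. Its intensity is Lebesgue measure, and distinct points of $\Pi$ have distinct times. Both $\bP$ and $\bP^0$ are $G$-ergodic.
\end{lemma}

\begin{proof}
The law of $\Pi_N$ has these symmetries, with time translations restricted to $N^{-1}\Z$. Given $L$, the values $P(n)$ and $P(n')$ are independent and uniform when $n\ne n'$. By Siegel's mean value formula, a bounded set contains on average $O(1/N)$ pairs of distinct points with $n=n'$. So the first two factorial moment measures of $\Pi_N$ converge to Lebesgue measure. Hence the counts are uniformly integrable, $\Pi$ has unit intensity, and its times are distinct. It also follows that $\bP^0$ is the limit of the laws of $\Pi_N$ on $Y^0=\{P(0)=0\}$.

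Since $\SL_k(\Z)$ is ergodic on each power of $\T^k$, the group $G$ is ergodic on $Y$ and $Y^0$. By (T), averaging multiplies the variance of a bounded continuous function of $\Pi_N$ by at most $\rho_0^2$. This inequality passes to the limit, where it implies ergodicity.
\end{proof}

\subsection{Densities}

We state the next lemma in the generality needed later. Let $\Xi$ be a process of points $(\mathsf m,y)$ with locally finite intensity, where $y\in\R^l$ and the mark $\mathsf m$ includes the time. Let $\gamma=\gamma(\mathsf m)\in\R^n$ be continuous, with some linear function of $\gamma$ identically $1$. Suppose that the law of $\Xi$ is invariant under $y\mapsto y+u\gamma$ for all $l\times n$ matrices $u$, and let $\mathcal I$ be the invariant $\sigma$-algebra. By the ergodic theorem, almost surely
\begin{equation}\label{eq:density}
T^{-l}\sum_{(\mathsf m,y)\in\Xi}\delta_{(\mathsf m,\,y/T)}\longrightarrow\nu\otimes dy\qquad(T\to\infty).
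\end{equation}
We call $\nu$ the \emph{density} and write $\langle h\rangle=\int h\,d\nu$. The density of a configuration is unchanged by shears and by $\SL_l(\R)$.

\begin{lemma}\label{lem:trans}
Conditionally on $\mathcal I$, the $j$-th moment measure of $\Xi$ equals $(\nu\otimes dy)^{\otimes j}$ on the set of $j$-tuples whose vectors $\gamma$ are linearly independent.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_j\ge0$ be continuous with compact support, the product of the supports lying in this set. Let $\varphi$ be a smooth compactly supported probability density on matrices, and let $\varphi_{\gamma_1,\dots,\gamma_j}$ be the resulting density of $(u\gamma_1,\dots,u\gamma_j)$. For each tuple of points,
\[
\int\varphi(u)\prod_if_i(\mathsf m_i,y_i+Tu\gamma_i)\,du
=T^{-jl}\Big(\varphi_{\gamma_1,\dots,\gamma_j}\big(-\tfrac{y_1}T,\dots,-\tfrac{y_j}T\big)+o(1)\Big)\prod_i\int f_i(\mathsf m_i,y)\,dy
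\]
uniformly, and the left side vanishes unless all $|y_i|\le CT$. Sum over tuples. By \eqref{eq:density} the right side tends to $\prod_i\int f_i\,d\nu\,dy$. By the ergodic theorem the left side tends to $\E[\prod_i\Xi(f_i)\mid\mathcal I]$.
\end{proof}

For a $\cP$-invariant process we take $\gamma=(1,s,\dots,s^d)$. As $d\ge2$, the lemma covers any three distinct times. The same computation with $j=1$ shows that if a configuration $\Lambda$ has density $\nu$, and $f$ is continuous with compact support in $\{s\ne0\}$, then
\begin{equation}\label{eq:avg}
\lim_{T\to\infty}\avg_{u\in\cP_0,\,|u|\le T}(u\Lambda)(f)=\int f\,d\nu\,dy .
\end{equation}
From now on a \emph{coupling} always means a $\cP$-invariant joint law.

\begin{lemma}\label{lem:limits}
Consider a convergent sequence of couplings of two processes, each having distinct times and density $\iota\,ds$. Let the points of the first process carry marks in a compact space.
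\begin{enumerate}
\item If the marked densities are non-random and converge to $\nu$, then the limit has density $\nu$ almost surely.
\item Suppose a mark in $\R^k\cup\{\infty\}$ records the displacement to the point of the second process with the same time, with value $\infty$ if there is none. Then it has the same meaning in the limit.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:trans}, a sum of bounded functions of the marks over a bounded time interval and $|y|\le T$ has variance $O(T^k)$, uniformly along the sequence. This gives (1). By the same lemma, a bounded set contains on average $O(\delta)$ pairs with $0<|s-s'|<\delta$. So no new coincidences of times appear in the limit, which gives (2).
\end{proof}

\section{Symmetric factors are not sparse}\label{sec:gap}

A \emph{factor} is a point process that is a measurable function of $\Pi$ commuting with $\cP$. It is \emph{symmetric} if it also commutes with $G$ and with time translations. By Lemma~\ref{lem:limit}, a symmetric factor of finite intensity has density $\iota\,ds$ for a constant $\iota$.

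\begin{proposition}\label{prop:gap}
There is $\iota_0>0$ such that every symmetric factor with distinct times and $0<\iota<\infty$ satisfies $\iota\ge\iota_0$.
\end{proposition}

Expand functions on $Y$ as
\[
F(L,P)=\sum_{\xi\in(L^*)^{d+1}}\hat F(L^*,\xi)\,e^{2\pi i\sum_j\xi_j\cdot\alpha_j}.
\]
The \emph{rank} of $\xi$ is the dimension of the span of $\xi_0,\dots,\xi_d$. A frequency of rank one with $\xi_0\ne0$ can be written uniquely as $(\zeta_0v,\dots,\zeta_dv)$, with $v$ primitive in $L^*$, $\zeta\in\Z^{d+1}$ and $\zeta_0\ge1$. Let $\cH\subset L^2(Y)$ be the space of $F$ for which $\hat F$ is supported on these frequencies and depends only on $(\zeta,v)$. Let $\pi$ be the orthogonal projection onto $\cH$.

\begin{lemma}\label{lem:Lq}
The operator $\pi$ is bounded on $L^q(Y)$ for $2\le q<4$.
\end{lemma}

\begin{proof}
For a prime $p$, let $T_pF(L,P)$ be the average of $F(p^{1/k}L',p^{1/k}P)$ over the lattices $L'\supset L$ of index $p$. Both $T_p$ and $T_p^*$ are Markov operators. With $M$ running over the sublattices of index $p$ in $L^*$,
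\[
\widehat{T_pF}(L^*,\xi)=\avg_M\ \mathbf 1_{\xi\in M^{d+1}}\,\hat F(p^{-1/k}M,p^{-1/k}\xi).
\]
Suppose that a part of this operator uses at most a proportion $a$ of the $M$ for each $(L^*,\xi)$, and at most a proportion $b$ of the $L^*\supset M$ for each $(M,\xi)$. By Cauchy--Schwarz its norm is at most $\sqrt{ab}$.

Consider $\xi_0\ne0$. Let $W$ be the span of $\xi_0$ and of the first $\xi_j$ not parallel to it, if there is one, and let $w=\dim W$. The part of $T_p$ with $M\supset L^*\cap W$ has $a\le p^{-w}$. In the other part $L^*/M$ is generated by a vector of $W$, so $b\le p^{w-k}$. Since $k\ge4$, the norm of $T_p$ on frequencies of rank at least two is at most $2/p$. In rank one, the second part has norm at most $p^{-3/2}$.

It remains to study the first part in rank one. It preserves $\zeta$. By Siegel's unfolding, the measure on pairs $(L^*,v)$ is a multiple of $dv$ times the invariant probability on the space $X_v$ of lattices in which $v$ is primitive. The operator is the product of the constant $(p^{k-1}-1)/(p^k-1)$, the substitution $v\mapsto p^{-1/k}v$, which is $\sqrt p$ times an isometry, and the Markov operator $T'$ that averages over the $M$ containing $v$.

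A point of $X_v$ is a lattice $L^*/\Z v$ of dimension $k-1$ together with a character of that lattice. Expand in Fourier series in the character. On nonzero modes the count above, in dimension $k-1$, gives $\|T'\|\le2p^{-1/2}$. On the zero mode $T'$ is the usual Hecke operator on $\SL_{k-1}(\R)/\SL_{k-1}(\Z)$. As $k-1\ge3$, its norm on functions of mean zero is $O(p^{-1/2+\delta})$ for every $\delta>0$, by Clozel, Oh and Ullmo \cite{COU}.

Thus, on frequencies with $\xi_0\ne0$ and up to an error $O(1/p)$, the operator $\sqrt p\,T_p$ is the direct sum of an isometry of $\cH$ and an operator of norm $O(p^{-1/2+\delta})$. Let $A_p=pT_p^*T_p(1-E_0)$, where $E_0$ averages over $\alpha_0$. Then
\[
\|A_p-\pi\|_{L^2\to L^2}\le Cp^{-1+2\delta},\qquad\|A_p\|_{L^\infty\to L^\infty}\le2p .
\]
Take primes $p_j\in[2^j,2^{j+1}]$. By the Riesz--Thorin theorem, $A_{p_{j+1}}-A_{p_j}$ has norm $O(p_j^{1-4(1-\delta)/q})$ on $L^q$. This is summable for small $\delta$.
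\end{proof}

Let $G\ltimes\R^k$ act on $Y$, with $y\in\R^k$ adding $N^{-1/k}y$ to $P$. Then $\Pi_N$ is equivariant and $\cH$ is invariant.

\begin{lemma}\label{lem:isol}
The irreducible representation $L^2(\R^k)$ of $G\ltimes\R^k$ is not weakly contained in the direct sum, over $N$, of the representations on $\cH^\perp$.
\end{lemma}

\begin{proof}
Translations act trivially on the frequencies with $\xi_0=0$, so we may ignore them. Let $S\cong\SL_{k-1}(\R)\ltimes\R^{k-1}$ be the stabiliser of a frequency $\xi_0\ne0$. By the imprimitivity theorem of Mackey and Green \cite{Wi}, induction identifies the representations of $S$ with the representations of $G\ltimes\R^k$ having no translation-invariant vector, and it preserves weak containment in both directions. The trivial representation corresponds to $L^2(\R^k)$.

In our case $S$ acts on the square-integrable functions of $(L^*,\xi)$ with $\xi_0$ fixed. There are no fixed vectors in rank at least two, because $S$ preserves no finite measure on $\R^k\setminus\R\xi_0$. In rank one the fixed vectors are the functions of $\zeta$, because $S$ is transitive on $X_v$. So $\cH^\perp$ corresponds to a representation of $S$ without fixed vectors. The lemma follows since $S$ has property (T) for $k\ge4$ \cite{BHV}.
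\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
We compute a third moment in two ways. Fix pairwise non-parallel vectors $w_1,w_2,w_3$ with sum zero. Fix smooth compactly supported functions $\chi\ge0$ on $\R$ and $\psi$ on $\R^k$, with $\chi\ne0$, $\int\psi=0$ and $\hat\psi(w_i)\ne0$. Constants below do not depend on the factor $\Xi$.

Put $X=\Xi(\chi\otimes\psi)$. By Lemma~\ref{lem:trans}, $X\in L^3(\bP)$, and its matrix coefficient under $G\ltimes\R^k$ is $\iota\|\chi\|_2^2$ times that of $\psi\in L^2(\R^k)$. Take bounded continuous functions $F^{(j)}\to X$ in $L^3$, and let $F_N=F^{(j_N)}(\Pi_N)$, where $j_N\to\infty$ so slowly that
\begin{equation}\label{eq:approx}
\lim_{j\to\infty}\limsup_{N\to\infty}\|F_N-F^{(j)}(\Pi_N)\|_3=0 .
\end{equation}
The matrix coefficients of $F_N$ converge locally uniformly to that of $X$. Those of $F_N-\pi F_N$ are dominated by them as positive definite functions. So by irreducibility any limit of the latter is a multiple of the coefficient of $\psi$, and by Lemma~\ref{lem:isol} the multiple is zero. Thus $Z=\pi F_N$ satisfies $\|Z-F_N\|_2\to0$. By \eqref{eq:approx} and Lemma~\ref{lem:Lq}, used with $q=3$ and $q=7/2$, the functions $|Z-F_N|^3$ are uniformly integrable. Hence $\|Z-F_N\|_3\to0$.

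Choose Schwartz functions $\phi_i$ with $\hat\phi_i$ supported very near $w_i$, such that $\hat\phi_i\hat\psi$ is non-negative and is positive at $w_i$. Let $C_i$ be convolution with $\phi_i$ under the translation action, which multiplies $\hat F$ by $\hat\phi_i(N^{-1/k}\xi_0)$. Let $C_0$ be the average over the time shifts $P\mapsto P(\cdot+h)$, $0\le h<N$. Put
\[
Z_1=C_0C_1Z,\qquad Z_2=C_2Z,\qquad Z_3=C_3Z .
\]

Fix $L$, and write the frequencies of $Z$ as $\xi=(v,r_1v,\dots,r_dv)$ with $v\in L^*$ and $r\in\mathbb Q^d$. If frequencies of $Z_1,Z_2,Z_3$ sum to zero, their vectors $v_i$ are pairwise non-parallel. Then $v_1+v_2+v_3=0$ is the only linear relation between them, so the three have the same $r$. Therefore
\[
\big|\E[Z_1Z_2Z_3\mid L]\big|\le\sum_r\sum_{v_1+v_2+v_3=0}\prod_i|\hat Z_i(r,v_i)|\le C\,\E[|Z|^2\mid L]\sum_v\sup_r|\hat Z_1(r,v)| .
\]
The time shift by $h$ fixes $v$ and adds $h$ to $r_1$, so it acts freely. By Cauchy--Schwarz,
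\[
\sup_r|\hat Z_1(r,v)|\le CN^{-1/2}\Big(\sum_r|\hat Z(r,v)|^2\Big)^{1/2}.
\]
Only $v$ with $|v|\le CN^{1/k}$ occur. By Siegel's formula and Markov's inequality, there is an event $\mathcal A_N$ depending only on $L$, of probability at least $1/2$, on which there are at most $CN$ such $v$ and $\E[|Z|^2\mid L]\le C\iota$. A further use of Cauchy--Schwarz gives
\[
\big|\E[\mathbf 1_{\mathcal A_N}Z_1Z_2Z_3]\big|\le C\iota^{3/2}.
\]

Pass to a joint limit of $(\mathbf 1_{\mathcal A_N},\Pi_N)$, in which the limit event $\mathcal A$ is $\cP$-invariant. By \eqref{eq:approx}, the expectation converges to $\E[\mathbf 1_{\mathcal A}\prod_i\Xi(f_i)]$. Here $f_i=\chi_i\otimes(\psi*\phi_i)$, where $\chi_1$ is an average of translates of $\chi$ and $\chi_2=\chi_3=\chi$. Since $\int f_i=0$, Lemma~\ref{lem:trans} shows that this equals $\Pr(\mathcal A)\,\iota\int f_1f_2f_3$. The integral is a positive constant, so $\iota\le C\iota^{3/2}$.
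\end{proof}

\section{Predictable points}\label{sec:pred}

\emph{From here until Section~\ref{sec:end} we assume that $\Pi$ is not the Poisson process.} A \emph{period} of a law on configurations is a nonzero translation of $y$ that preserves it.

\begin{proposition}\label{prop:K}
There are a symmetric factor $K$ with distinct times and $1\le\iota<\infty$, and constants $0<\eps<R$ and $\eta_0>0$, with the following properties. Write $I=[-R,R]$.
\begin{itemize}
\item[(a)] The Palm law of $K$ is $G$-ergodic.
\item[(b)] If two copies of $K$ are coupled so that the density of $K\triangle K'$ gives $I$ mass at most $\eta_0$, then $K=K'$.
\item[(c)] Give $K$ any marks such that the marked law is $\cP$-invariant, and let $W$ be $(-R,-\eps)$ or $(\eps,R)$. For a typical point $x$, the conditional law of $K-x$ restricted to times in $W$, given the time and mark of $x$, almost surely has no period.
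\end{itemize}
\end{proposition}

Fix smooth functions $f_i\ge0$ with compact support in $\{s<0\}$, such that the expectations of the functionals $F_i(\Lambda)=e^{-\Lambda(f_i)}$, $i\ge1$, determine the law of a process on $\{s<0\}$.

Suppose that $\E^0F_i=\E F_i$ for all $i$. For a test function $f\ge0$ put $\varphi(t)=\E\exp(-\Pi(f\mathbf 1_{s<t}))$. Telescoping over the points in order of time gives
\[
\varphi(t)=1-\int_{s<t}\varphi(s)\big(1-e^{-f(s,y)}\big)\,ds\,dy ,
\]
so $\Pi$ is Poisson. (This is Watanabe's characterisation.) We may therefore assume that $b=|\E^0F_1-\E F_1|>0$.

The following quantity measures how far the past of a location $z$ is from that of a point of $\Pi$:
\[
\Delta_i(\Lambda,z)=\esssup_{g\in G}\ \limsup_{J\to\infty}\ \limsup_{T\to\infty}\Big|\frac1J\sum_{t=1}^J\ \avg_{u\in\cP_0,\,|u|\le T}F_i\big(ua_tg(\Lambda-z)\big)-\E^0F_i\Big| .
\]
It is unchanged when $G$, $\cP$ or a time translation acts on the pair $(\Lambda,z)$. By (M), $a_1$ is ergodic for $\bP^0$, so $\Delta_i(\Pi,z)=0$ for all $z\in\Pi$. By \eqref{eq:avg}, if $\Lambda\triangle\Lambda'$ has density $\nu$, then for every $z$, of time $s_z$,
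\begin{equation}\label{eq:lip}
|\Delta_i(\Lambda,z)-\Delta_i(\Lambda',z)|\le\int f_i(s-s_z,y)\,d\nu(s)\,dy .
\end{equation}

Call a simple point process coupled with $\Pi$ \emph{$j$-admissible} if it has locally finite intensity, has a bounded number of points at each time, and satisfies $\Delta_i(\Pi,z)\le b/(2j)$ for all its points $z$ and all $i\le j$.

\begin{lemma}\label{lem:max}
There is a $j$-admissible symmetric factor $\Xi_j$, with distinct times, that almost surely contains any given $j$-admissible process.
\end{lemma}

\begin{proof}
We first bound the intensity of an admissible process $\Xi$. Let $D$ be a small box centred at $z_0=(s_0,0)$. For $g\in G$ put
\[
X_t=(a_tg\Xi)(D),\qquad F^t=F_1(a_tg\Pi-z_0),\qquad\bar X=\E[X_t\mid\mathcal I].
\]
The last variable does not depend on $t$. For $z\in D$, the difference between $F^t$ and $F_1(a_tg\Pi-z)$ is at most $C\operatorname{diam}D$ times the number of points of $a_tg\Pi-z_0$ in a fixed compact subset of the past. By Lemma~\ref{lem:trans}, if $D$ is small enough in terms of $f_1$ and $b$,
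\[
\Big|\E[X_tF^t]-\E\sum_{z\in a_tg\Xi\cap D}F_1(a_tg\Pi-z)\Big|\le\frac b4\,\E\bar X .
\]
By invariance we may insert the average over $\cP_0$ in the sum. So for almost every $g$, the Ces\`aro means of $\E[X_tF^t]$ are asymptotically within $\frac{3b}4\E\bar X$ of $\E^0F_1\cdot\E\bar X$. On the other hand $a_1$ is ergodic for $\bP$, so the Ces\`aro means of $\E[\bar XF^t]$ tend to $\E F_1\cdot\E\bar X$. Hence
\[
\frac b4\,\E\bar X\le\limsup_{t\to\infty}\|X_t-\bar X\|_2\le(\E\bar X)^{1/2}.
\]
The last step uses Lemma~\ref{lem:trans} for pairs with distinct times. Pairs of distinct points with the same time contribute $o(1)$, since $a_tg$ separates them for almost every $g$. Thus $\E\,\Xi(D)\le16/b^2$.

Admissible factors are closed under finite unions, and their intensities are uniformly bounded. So some countable union $\Xi_j$ of them has finite intensity and almost surely contains each of them. The class of admissible factors is preserved by $G$ and by time translations, so $\Xi_j$ is symmetric.

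Now let $\Xi$ be any admissible process. A union of $M$ copies of $\Xi$, conditionally independent given $\Pi$, is admissible. Its intensity is at least $M$ times that of the diffuse part of $\E[\Xi\mid\Pi]$, so this diffuse part vanishes. For each $\delta>0$ the atoms of $\E[\Xi\mid\Pi]$ of mass at least $\delta$ form an admissible factor. Hence $\Xi\subset\Xi_j$.

Finally, let $O\subset\R^k\setminus\{0\}$ be the set of displacements from a typical point of $\Xi_j$ to the other points with the same time. Its law is $G$-invariant. If $O$ can be non-empty, it meets a small ball $B$ around $e_1$ with some probability $p>0$. There are at least $ce^{kt}$ disjoint rotated copies of $a_{-t}B$, all within distance $2e^t$ of the origin, and $O$ meets each with probability $p$. So $O$ has positive upper density with positive probability. This is impossible, because the density of $\Xi_j$ has no atoms in time.
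\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
The factors $\Xi_j$ decrease and contain $\Pi$. By Proposition~\ref{prop:gap}, applied to $\Xi_j\setminus\Xi_{j+1}$, they all equal one factor $K$ for $j\ge j_0$. Choose $\eps$ and $R$ so that $f_1,\dots,f_{j_0}$ are supported at times in $(-R,-\eps)$.

Every $\Delta_i$ vanishes on $K$. This has two consequences. First, the past of $\Pi$ seen from a typical point of $K$ has the same law as under $\bP^0$. So if $h(z)$ depends only on $z$ and on the points of $\Pi$ strictly before $z$,
\begin{equation}\label{eq:comp}
\E\sum_{z\in\Pi}h(z)=\frac1\iota\,\E\sum_{z\in K}h(z).
\end{equation}
Second, by \eqref{eq:lip} and Lemma~\ref{lem:max}, there is $\eta'>0$ with the following property.
\begin{itemize}
\item[($*$)] Couple two copies $\Pi,\Pi'$, with factors $K,K'$. If $z\in K'$ and the density of $\Pi\triangle\Pi'$ gives $s_z+(-R,-\eps)$ mass at most $\eta'$, then $z\in K$.
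\end{itemize}
Indeed, these points $z$ form a $j_0$-admissible process for $\Pi$.

We claim that, given $K$, each point of $K$ belongs to $\Pi$ independently with probability $1/\iota$. Let $\mathcal F_t$ be generated by $\Pi$ up to time $t$. Apply ($*$) to two copies that are conditionally independent given $\mathcal F_t$. This shows that $K$ up to time $t+\eps$ is $\mathcal F_t$-measurable.

Suppose that $K$ up to time $t'>t$ is $\mathcal F_t$-measurable. Given $\mathcal F_t$, the indicators $\mathbf 1_{z\in\Pi}$ of its points with times in $(t,t']$ are independent with mean $1/\iota$: apply \eqref{eq:comp} to the latest of any finitely many of them. Resample each indicator independently with a small probability, and continue the two copies after $t'$ conditionally independently. By ($*$), this does not change $K$ up to time $t'+\eps$. A function of independent variables that is almost surely unchanged by such resampling is constant. So $K$ up to time $t'+\eps$ is $\mathcal F_t$-measurable. By induction all of $K$ is $\mathcal F_t$-measurable, for every $t$, and the claim follows.

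By the claim, the Palm law of $K$ is the law of $K$ under $\bP^0$, which proves (a). The claim also shows that the future of $\Pi$ seen from a typical point of $K$ has the same law as under $\bP^0$. So $K$ is contained in the factor obtained from the time-reversed construction. The two have the same density, so they are equal, and ($*$) also holds with the interval $(\eps,R)$.

For (b), take $\eta_0=\eta'$, and thin $K$ and $K'$ using the same coins at common points. This couples two copies of $\Pi$. If $|s|\le R+\eps$, one of the intervals $s\pm(\eps,R)$ lies in $I$. So $K=K'$ at these times, and we repeat the argument to reach all times.

For (c), thin $K$ independently of the marks to obtain $\Pi$. If periods exist, choose one, $\delta(x)$, measurably in the time and mark of $x$. For $W=(-R,-\eps)$ we then have $\Delta_i(\Pi,x+\delta(x))=0$ almost surely for $i\le j_0$. By Lemma~\ref{lem:max}, $x+\delta(x)\in K$, although $K$ has distinct times. The other interval is treated by time reversal.
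\end{proof}

\section{Rigidity of couplings}\label{sec:couplings}

The process $K$ might be invariant under more shears than those in $\cP$. We find all of them, and then show that they account for all couplings close to the diagonal.

\subsection{The full group of shears}

\begin{proposition}\label{prop:marks}
The points of $K$ can be given marks $\gamma\in\R^n$, for some $n$, with the following properties.
\begin{itemize}
\item[(a)] The marked law $\hat\bP$ is $G$-invariant and $G$-ergodic, and is invariant under the group $\cU$ of shears $y\mapsto y+u\gamma$, where $u$ is a $k\times n$ matrix.
\item[(b)] The functions $1,s,\dots,s^d$ are linear functions of $\gamma$. Moreover $\langle\gamma\gamma^{\mathsf T}\mathbf 1_I\rangle$ is the identity matrix, and $|\gamma|^2=\rho(s)$ for a real-analytic function $\rho$ on $\R$.
\item[(c)] Consider an $H$-invariant, $H$-ergodic coupling of the marked process with a copy $K'$ of $K$. Suppose that the points $x$ with time in $I$ and $K'\cap(x+\R e_1)=\emptyset$ have density at most $\eta_0/2$. Then $K'=\{x+(v\cdot\gamma)e_1:x\in K\}$ for some $v\in\R^n$.
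\end{itemize}
\end{proposition}

Call a random function $V:K\to\R$ a \emph{displacement} if the law of $(K,V)$ is $H$-invariant and $H$-ergodic, and $K'=\{x+V(x)e_1\}$ has the law of $K$. We first show that displacements satisfy a linear equation.

\begin{lemma}\label{lem:linear}
There are bounded kernels $\Phi^\pm_K(x,x')$ on pairs of points of $K$, supported on $\pm(s'-s)\in(\eps,R)$ and unchanged when $G$, $\cP$ or a time translation acts on $(K,x,x')$, such that the following holds. Every displacement $V$ is bounded on bounded time intervals and satisfies
\begin{equation}\label{eq:jacobi}
V(x)=\big\langle\Phi_K^\pm(x,\cdot)\,V\big\rangle\qquad\text{for all }x\in K .
\end{equation}
Moreover the bijection $x\mapsto x+V(x)e_1$ carries $\Phi^\pm_K$ to $\Phi^\pm_{K'}$.
\end{lemma}

The density in \eqref{eq:jacobi} exists by the ergodic theorem for the linear shears that fix $x$.

\begin{proof}
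We construct $\Phi^-$; the other kernel is symmetric. By Proposition~\ref{prop:K}(c) there is $F(\Lambda)=e^{-\Lambda(f)}$, with $f\ge0$ smooth and compactly supported at times in $(-R,-\eps)$, such that the Palm expectation of $F(K+y)$ is not constant in $y$. Translating and rotating $f$, we may assume that the Palm expectation $\phi(r)$ of $F(K+re_1)$ has $\phi'(0)\ne0$.

Look from a typical point $x$, and let $\E_x$ be conditional expectation on the $(H_1\ltimes\cP_0)$-invariant events. The Palm law of $K$ is $H_1$-ergodic, by (M). Applying this to $K$ and to $K'$ gives
\begin{equation}\label{eq:nonlin}
\phi(e^{-t}V(x))-\phi(0)=\E_x\big[F(a_t(K'-x))-F(a_t(K-x))\big].
\end{equation}
By \eqref{eq:avg}, the right side is at most $C\langle\min(1,e^{-t}|V|)\mathbf 1_{[s-R,s]}\rangle$ in modulus. This bound is non-random and tends to $0$ as $t\to\infty$, locally uniformly in $s$. Choosing $t$ so that $e^{-t}|V(x)|$ is a fixed small constant, we see that $V$ is bounded on bounded time intervals.

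Now multiply \eqref{eq:nonlin} by $e^t$ and use Taylor's formula. Counts have finite second moments under the Palm law, by Lemma~\ref{lem:trans}, so
\begin{equation}\label{eq:taylor}
\phi'(0)V(x)=-\lim_{t\to\infty}\E_x\Big[F(a_t(K-x))\sum_{x'\in K}(\partial_{y_1}f)(a_t(x'-x))\,V(x')\Big].
\end{equation}
Write $x'-x=(\sigma,y)$, let $\ell_{\sigma,y}$ be the shear $s\mapsto sy/\sigma$, and define $K_{x,x'}$ by $K-x=\ell_{\sigma,y}K_{x,x'}$. For a typical pair, $y$ is distributed according to Lebesgue measure, independently of the marked configuration $K_{x,x'}$. Given $\sigma$, the law of the unmarked $K_{x,x'}$ is invariant under $G$ and under the shears vanishing at $0$ and $\sigma$. Integrating over $y$ replaces the factor multiplying $V(x')$ in \eqref{eq:taylor} by $\Psi_\sigma(a_tK_{x,x'})$, where
\[
\Psi_\sigma(\Lambda)=-\int F(\ell_{\sigma,y}\Lambda)\,\partial_{y_1}f(\sigma,y)\,dy .
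\]
Both $V(x')$ and the conditioning events are $H_1$-invariant. So we may replace $\Psi_\sigma\circ a_t$ by the limit of its $H_1$-averages. By (M), this limit is the projection of $\Psi_\sigma$ onto the $G$-invariant functions, which does not depend on $t$. Call it $\phi'(0)\Phi^-$. By (M) again it is invariant under the shears vanishing at $0$ and $\sigma$. This gives the stated invariance and \eqref{eq:jacobi}.

Finally, $K_{x,x'}$ and the corresponding configuration for $K'$ differ by displacements along $e_1$. After applying $a_t$, their distance tends to zero in probability, while their laws and their values of $\Phi^-$ do not change. By Lusin's theorem these two values are equal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:marks}]
Call $V$ a \emph{solution} if the law of $(K,V)$ is $\cP$-invariant, and $V$ is bounded on bounded time intervals and satisfies both equations \eqref{eq:jacobi}. Linear combinations of solutions satisfy
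\begin{equation}\label{eq:sup}
\sup_{s\in I}|V|\le C\langle|V|\mathbf 1_I\rangle ,
\end{equation}
and their values at times in $I$ determine all their values. If $V_1,\dots,V_j$ are orthonormal for $\langle VV'\mathbf 1_I\rangle$, then \eqref{eq:sup} gives $\sum_iV_i^2\le C$ on $I$, so $j$ is bounded.

Take countably many solutions, conditionally independent given $K$, whose span has the largest possible expected dimension. Any further solution lies in this span. In particular a conditionally independent copy of the family has the same span, so the span is a function $\cE(K)$ of $K$. It is equivariant under $G$, $\cP$ and time translations, and by ergodicity it has constant dimension $n'$.

A uniformly random orthonormal basis of $\cE(K)$ gives marks $\hat\gamma\in\R^{n'}$. Let $\hat\bP$ be a typical $H$-ergodic component of this marked law. By (M) it is $G$-invariant and $G$-ergodic. Every $H$-ergodic law of a copy of $K$ with an orthonormal basis of $\cE(K)$ has the form $o\hat\bP$ with $o\in\mathrm O(n')$. Indeed, its average over $\mathrm O(n')$ is the uniform law, and ergodic decompositions are unique. Let $U$ be the subspace of those $v\in\R^{n'}$ for which all shears $y\mapsto y+(v\cdot\hat\gamma)e$, $e\in\R^k$, preserve $\hat\bP$. Let $\gamma$ be the orthogonal projection of $\hat\gamma$ onto $U\cong\R^n$. Then (a) holds, and $\langle\gamma\gamma^{\mathsf T}\mathbf 1_I\rangle$ is the identity.

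We prove (c). Apply $a_t$ to the coupling and take a limit as $t\to\infty$. By Lemma~\ref{lem:limits} and Proposition~\ref{prop:K}(b), the points with no partner along $e_1$ have density zero, so there are none. Thus $K'$ is given by a displacement $V$. Add the remaining coordinates of $\hat\gamma$ conditionally independently and pass to an ergodic component. By Lemma~\ref{lem:linear}, $V=v\cdot\hat\gamma$, and $v$ is constant by ergodicity. The same lemma shows that $\hat\gamma$, carried over to $K'$, is an orthonormal basis of $\cE(K')$. So the shear by $(v\cdot\hat\gamma)e_1$ takes $\hat\bP$ to some $o\hat\bP$. Both laws are $G$-invariant, so the shear by $e^{-t}(v\cdot\hat\gamma)e_1$ does the same. Letting $t\to\infty$ gives $o\hat\bP=\hat\bP$. Since $G$ is transitive on nonzero vectors, $v\in U$.

Applying (c) to the shears $s^je_1$ shows that $s^j$ is linear in $\gamma$. It remains to find $\rho$. By (c), the space $U(K)=\{v\cdot\gamma\}$ is the span of all displacements. So it depends only on $K$ and is equivariant under time translations. The $(G\ltimes\cP)$-equivariant sections $q$ of $U(K)\otimes U(K)$ form a finite-dimensional space, since their pointwise inner products are constant. For each of them, $q(x,x)$ is a function $\rho_q$ of the time of $x$ alone, by Proposition~\ref{prop:K}(a). The $\rho_q$ form a finite-dimensional translation-invariant space of locally bounded functions, so they are exponential polynomials. The function $|\gamma|^2$ is one of them.
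\end{proof}

\subsection{Local rigidity}

Let $\bP_c$ denote the $\cU$-ergodic components of $\hat\bP$. By (T) and the Borel--Cantelli lemma, applied to a countable determining family of bounded continuous $\SO(k)$-finite functions, almost every component satisfies
\begin{equation}\label{eq:equi}
\int_{\SO(k)}(a_{-t}o)_*\bP_c\,do\longrightarrow\hat\bP\qquad(t\to\infty,\ t\in\mathbb N).
\end{equation}
Let $\cC_0$ be a set of components on which this convergence is uniform. By Egorov's theorem its measure can be arbitrarily close to $1$.

In a $\cU$-invariant coupling of two copies of $\bP_c$, two points with the same time have the same mark. Otherwise $\cU$ would translate their relative position freely, which no finite invariant measure allows. Let $V(x)\in\R^k\cup\{\infty\}$ be the relative position of the point of the second copy with the same time as $x$, or $\infty$ if there is none.

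\begin{proposition}\label{prop:rigid}
There is $\eta>0$ such that the following holds for $c\in\cC_0$. If a $\cU$-invariant, $\cU$-ergodic coupling of two copies of $\bP_c$ has $\langle\min(1,|V|)\mathbf 1_I\rangle\le\eta$, then there is $u\in\cU$ with $V=u\gamma$ at all points with time in $I$.
\end{proposition}

\begin{proof}
For such a coupling put
\[
D(t)=\inf_{u\in\cU}\big\langle\min(1,e^t|V-u\gamma|)\mathbf 1_I\big\rangle .
\]
Then $D(t)\le D(t+1)\le eD(t)$, and the conclusion is equivalent to $D\equiv0$.

We claim that for any sequence of such couplings and integers $t_j\to\infty$ with $D_j(t_j)\le\eta_0/4$, we have $D_j(t_j)\to0$. Shearing the second copy, we may assume that $u=0$ nearly attains the infimum. Mark the points with $W=e^{t_j}V$. Along a subsequence, the density of $(\gamma,W)$ on $I$ converges to a measure $\nu$ with $\nu(W=\infty)\le\eta_0/2$.

Apply $a_{-t_j}o$ to both copies, with $o$ uniform in $\SO(k)$, keeping a record of $o$ and of the marks $W$. Take a limit. By \eqref{eq:equi}, both marginals are $\hat\bP$. By Lemma~\ref{lem:limits}, the density of $(\gamma,W)$ is $\nu$, points with $W\ne\infty$ have a partner at relative position $(oW)_1e_1$, and points with $W=\infty$ have no partner. These facts persist if we take a limit of averages over $H_1$ and then an $H$-ergodic component. By Proposition~\ref{prop:marks}(c), $W$ is finite $\nu$-almost everywhere and $(oW)_1$ is a linear function of $\gamma$. This holds for almost every $o$, so $W=u\gamma$ for some $u$. The claim follows.

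If $D\not\equiv0$, the claim applied to a single coupling shows that $D(t)>\eta_0/4$ for large $t$. Suppose that $D_j\not\equiv0$ and $D_j(0)\to0$. Let $t_j$ be the last integer with $D_j(t_j)\le\eta_0/4$. Then $t_j\to\infty$ and $D_j(t_j)\ge\eta_0/(4e)$, contradicting the claim.
\end{proof}

The proposition also applies to ergodic couplings of the restrictions to times in $I$, since these extend to ergodic couplings of the whole processes. We decrease $\eta$ so that, by Proposition~\ref{prop:marks}(b),
\begin{equation}\label{eq:small}
|u\gamma|\le r\text{ on }I\text{ outside a set of density }\eta\quad\Longrightarrow\quad|u|\le Cr .
\end{equation}

\section{Proof of the Poisson law}\label{sec:proof}

From now on we keep only the points with time in $I$, and write them as $x=(\gamma,y)$. Let $m$ be the density of the marks, which is non-random, and let $\Gamma$ be its compact support. We denote by $\gamma_0,\gamma_1,\gamma_2$ the linear functions of $\gamma$ that equal $1,s,s^2$ on $\Gamma$. The \emph{flat} of $x$ is the affine space $\{u\in\cU:y+u\gamma=0\}$. So $u\Lambda$, near the origin, shows the points of $\Lambda$ whose flats pass near $u$.

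\subsection{Deformations of the flats}

Choose a decomposition of $\R^n$ into a direct sum, with as many summands as possible, such that $\Gamma$ lies in the union of the summands. Each summand is spanned by the marks in it. By maximality, a linear map of a summand that has almost all of these marks as eigenvectors is a scalar.

Let $\mathcal J$ be the ideal of real-analytic functions on $\{\gamma_0=1\}$ that vanish on $\Gamma$. For $\gamma\in\Gamma$ put
\[
T_\gamma=\{\dot\gamma:\ \dot\gamma_0=0,\ dq_\gamma(\dot\gamma)=0\text{ for all }q\in\mathcal J\}.
\]
This space lies in the summand containing $\gamma$. Let $\mathfrak b$ be the set of matrices $B$ with $B\gamma\in T_\gamma+\R\gamma$ for all $\gamma\in\Gamma$. Equivalently, the vector field $B\gamma-(B\gamma)_0\gamma$ preserves $\mathcal J$. So $\mathfrak b$ is a Lie algebra, and by analyticity $e^B\gamma/(e^B\gamma)_0$ is a common zero of $\mathcal J$ when $\gamma\in\Gamma$ and $B\in\mathfrak b$ is small.

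A \emph{correction} is a map
\[
\psi(\gamma,y)=\frac{(e^B\gamma,\ e^{A}y+w\gamma)}{(e^B\gamma)_0},
\]
where $B\in\mathfrak b$ is small, $w\in\cU$, and $A$ is a small $k\times k$ matrix that depends only on the summand containing $\gamma$. It acts on flats through an affine map of $\cU$. Small corrections can be composed. We put $|\psi|_T=|A|+|B|+|w|/T$.

The next lemma fails for $d=1$, and this is what allows random lattices as limits in that case.

\begin{lemma}\label{lem:affine}
Let $\cD\subset\cU$ be open and convex, and let $v:\cD\to\cU$ be bounded and measurable. Suppose that for $m\otimes dy$-almost every $(\gamma,y)$ there are $\dot\gamma\in T_\gamma$ and $\dot y$ such that
\begin{equation}\label{eq:functional}
v(u)\gamma=\dot y+u\dot\gamma\quad\text{for almost every }u\in\cD\text{ in the flat of }(\gamma,y).
\end{equation}
Then $v(u)\gamma=uB\gamma-Au\gamma+w\gamma$, with $B\in\mathfrak b$, $w\in\cU$ and $A$ depending only on the summand.
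\end{lemma}

\begin{proof}
For almost every $\gamma$, the map $h\mapsto(\partial_hv)\gamma$ on $\{h:h\gamma=0\}$ has the form $h\mapsto h\dot\gamma$ with $\dot\gamma\in T_\gamma$. This is a linear system with constant coefficients, so after mollifying we may assume that $v$ is smooth. If $h$ vanishes on a summand then so does $\partial_hv$. We may therefore treat the summands separately, and we assume that there is only one.

Write $u_j$ and $v_i$ for the rows of $u$ and $v$. Let the derivative of $v_i$ with respect to $u_j$, in the direction of a row vector $h$, be $hB_{ij}(u)$. The system says that $B_{ij}\gamma\equiv\delta_{ij}\dot\gamma$ modulo $\gamma$. So $B_{ij}=c_{ij}\mathrm{Id}$ for $i\ne j$, the differences $B_{ii}-B_{jj}$ are scalars, and $B_{ii}(u)\in\mathfrak b$.

Let $i\ne j$, and let the column vector $\ell$ be the gradient of $c_{ij}$ with respect to $u_i$. By equality of mixed derivatives, the derivative of $B_{ii}$ with respect to $u_j$ in the direction $h$ is the matrix $\ell h$. This matrix lies in $\mathfrak b$ for every $h$, so $\ell-\ell_0\gamma\in T_\gamma$ for all $\gamma\in\Gamma$. Applying this to $\gamma_2-\gamma_1^2\in\mathcal J$ gives
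\[
\ell_2-2\ell_1s+\ell_0s^2=0
\]
for infinitely many $s$, so $\ell_0=\ell_1=\ell_2=0$. Applying it to $|\gamma|^2-\rho(\gamma_1)\in\mathcal J$ then gives $\ell\cdot\gamma=0$ on $\Gamma$. Hence $\ell=0$.

So $B_{ii}$ does not vary with $u_j$ for $j\ne i$. Modulo scalars all the $B_{ii}$ agree, so they equal one constant $B\in\mathfrak b$. After subtracting $uB$ from $v$, we have $B_{ij}=c_{ij}\mathrm{Id}$ for all $i,j$. Equality of mixed derivatives in two independent directions $h,h'$ now shows that the $c_{ij}$ are constant.
\end{proof}

\subsection{Comparing two samples}

For a typical point $x$ of a configuration $\Lambda$, let $\bQ_x$ be the limiting distribution of $u(\Lambda\setminus\{x\})$ when $u$ is uniform in a large ball of the flat of $x$. It exists by the ergodic theorem, and is the conditional law given the corresponding invariant $\sigma$-algebra. It has intensity $m\otimes dy$, and by Proposition~\ref{prop:K}(c) it has no period.

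Consider configurations with $n+2$ distinguished points, $(\Lambda,x_1,\dots,x_{n+2})$, under the $\sigma$-finite measure obtained from $\hat\bP$ by summing over tuples. By the ergodic theorem and the theorems of Egorov and Lusin, almost all of them lie in a countable union of compact sets $\cC$ with the following properties.
\begin{itemize}
\item[(i)] The component $\bP_c$ of $\Lambda$ belongs to a fixed set $\cC_0$ as above. It and the laws $\bQ_{x_i}$ are continuous on $\cC$, and the $\bQ_{x_i}$ have no period.
\item[(ii)] The following limits hold uniformly on $\cC$ as $T\to\infty$. The convergence \eqref{eq:density} holds with density $m$. For $u$ uniform in $T$ times any fixed ball, the law of $u\Lambda$ tends to $\bP_c$, together with the second moments of counts. For $u$ uniform in $T$ times any fixed ball of the flat of $x_i$, dilated about its point nearest to $0$, the law of $u(\Lambda\setminus\{x_i\})$ tends to $\bQ_{x_i}$.
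\end{itemize}

\begin{proposition}\label{prop:proj}
Each element $(\Lambda,x_1,\dots,x_{n+2})$ of $\cC$ has a neighbourhood in $\cC$ with the following property. For every $(\Lambda',x_1',\dots,x_{n+2}')$ in it, some invertible linear map sends the mark of $x_i'$ to a multiple of the mark of $x_i$, for all $i$.
\end{proposition}

Put $d_T(x,x')=T|\gamma-\gamma'|+|y-y'|$. For a small constant $\kappa$, say that two elements of $\cC$ are \emph{$(T,\psi)$-matched} if $d_T(x_i,\psi x_i')\le\kappa$ for all $i$, and all but $\kappa T^k$ points of $\Lambda$ with $|y|\le T$ have a partner in $\psi\Lambda'$ at $d_T$-distance at most $\kappa$.

\begin{lemma}\label{lem:step}
There are positive constants $\kappa,c_0,C_0,\delta,T_0$ with the following property. Suppose that two elements of $\cC$ are within distance $\delta$ and are $(T,\psi)$-matched, with $T\ge T_0$ and $|\psi|_T\le\delta$. Then they are $((1+c_0)T,\psi'\psi)$-matched for some correction with $|\psi'|_T\le C_0/T$.
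\end{lemma}

\begin{proof}
Fix $\eps_1>0$ with $2\iota\eps_1\le\eta/4$. There is $c_0>0$ such that the flat of any $(\gamma,\bar y)$ with $|\bar y|\le1+c_0$ contains a ball $\mathcal B$ of radius $c_0$ on which
\begin{equation}\label{eq:ball}
|\bar u\gamma'|<1\quad\text{for all }\gamma'\in\Gamma\text{ with }|s'-s|\ge\eps_1 .
\end{equation}
Indeed, centre $\mathcal B$ at the quadratic shear $s'\mapsto-\bar y\,(1-(s'-s)^2/4R^2)$. Constants $C$ below do not depend on $\kappa$, which we take sufficiently small.

We argue by contradiction, along a sequence with $\delta\to0$ and $T\to\infty$, passing to subsequences freely. Both elements converge to the same element of $\cC$, with laws $\bP_c$ and $\bQ_{x_i}$. Since $|\psi|_T\to0$, the configurations $\tilde\Lambda=\psi\Lambda'$ have the same limits in (ii) as $\Lambda$. Let $\bar u$ be uniform in a large ball, and take a limit of the law of
\[
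\big(\bar u,\ (T\bar u)\Lambda,\ (T\bar u)\tilde\Lambda\big).
\]
Given $\bar u$, the limit is a $\cU$-invariant coupling $\lambda_{\bar u}$ of two copies of $\bP_c$.

We use the following observation twice. Give the points of $\Lambda$ labels in a compact space. Suppose that the measures $T^{-k}\sum\delta_{(\gamma,y/T,\mathrm{label})}$ converge to $m(d\gamma)\,d\bar y\,\nu_{\gamma,\bar y}$, and carry the labels to the limit. The computation in Lemma~\ref{lem:trans}, with $j=1$ and $j=2$, shows that given $\bar u$ the labelled process has intensity $m(d\gamma)\,\nu_{\gamma,-\bar u\gamma}\otimes dy$, and that its second factorial moment measure is the square of this. The uniform integrability needed is provided by (ii). Hence, for almost every $\bar u$,
\begin{equation}\label{eq:local}
\text{the labelled density is }m(d\gamma)\,\nu_{\gamma,-\bar u\gamma}\text{ in almost every ergodic component.}
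\end{equation}

\emph{Step 1: most local couplings are small shears.} Label a matched point by $(\dot\gamma,\dot y)=(T(\gamma'-\gamma),\,y'-y)$, where $(\gamma',y')$ is its partner. Label all other points as unmatched, and let $\beta(\gamma,\bar y)$ be their limiting proportion. Under $\lambda_{\bar u}$, matched points have $V=\dot y+\bar u\dot\gamma=O(\kappa)$. Call $\bar u$ \emph{good} if $\int\beta(\gamma',-\bar u\gamma')\,dm(\gamma')\le\eta/2$. By \eqref{eq:local}, Proposition~\ref{prop:rigid} and \eqref{eq:small}, if $\bar u$ is good then every point has $|V|<r$, where $r=C\kappa$.

For $|s'-s|\ge\eps_1$ and $\bar u$ uniform in $\mathcal B$, the vector $\bar u\gamma'$ has bounded density and lies in the unit ball, by \eqref{eq:ball}. The integral of $\beta$ over $|\bar y|\le1$ is at most $\kappa$. So by Markov's inequality, for almost every flat, all but a proportion $C\kappa$ of $\mathcal B$ is good.

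\emph{Step 2: almost all points have partners.} Let $x=(\gamma,y)\in\Lambda$ with $|y|\le(1+c_0)T$, and let $\mathcal B$ be the ball for $(\gamma,y/T)$. Call $x'\in\tilde\Lambda$ a \emph{candidate} if $|\gamma'-\gamma|\le\eps_T$, where $\eps_T\to0$ sufficiently slowly. Let $E$ be the set of $u\in T\mathcal B$ at which exactly one candidate has $|y'+u\gamma'|\le2r$, and this candidate has $|y'+u\gamma'|<r$. In the limit, distinct points have distinct marks. So by Step 1 and Fubini's theorem, for all but $o(T^k)$ points $x$, the set $T\mathcal B\setminus E$ has relative measure at most $C\kappa$.

Fix such an $x$. Take $u\in E$ in the concentric ball of half the radius, with its candidate $x'$. Moving $u$ by $h$ within the flat changes $y'+u\gamma'$ by $h(\gamma'-\gamma)$. Since $\gamma_0=\gamma_0'=1$, the part of $\gamma'-\gamma$ orthogonal to $\gamma$ is comparable to $|\gamma'-\gamma|$. So $r\le|y'+u'\gamma'|\le2r$ for a fixed proportion of the $u'$ in the ball of radius $Cr/|\gamma'-\gamma|$ around $u$. These $u'$ are not in $E$. By the Hardy--Littlewood maximal inequality, this ball can lie in $T\mathcal B$ only for a proportion $C\kappa$ of the points $u$. For any other $u$ we get $T|\gamma'-\gamma|\le C\kappa$, and hence $d_T(x,x')\le C\kappa$.

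\emph{Step 3: the correction.} Label the points by $(\dot\gamma,\dot y)$ using these new partners. In the limit $\dot\gamma\in T_\gamma$, because the marks of $\tilde\Lambda$ are zeros of $\mathcal J$. Let $\cD=\{\bar u:\sup_\Gamma|\bar u\gamma|<1+c_0\}$. For almost every $\bar u\in\cD$, all points have $V=\dot y+\bar u\dot\gamma=O(\kappa)$. By Proposition~\ref{prop:rigid}, $V=v(\bar u)\gamma$, and by \eqref{eq:local} the matrix $v(\bar u)$ is the same in almost all ergodic components. Thus \eqref{eq:functional} holds. Every flat with $|\bar y|<1+c_0$ meets $\cD$, so Lemma~\ref{lem:affine} gives
\[
\dot\gamma=B\gamma-(B\gamma)_0\gamma,\qquad\dot y=A\bar y+w\gamma-(B\gamma)_0\bar y
\]
for almost all labels. Here $A,B,w$ can be taken bounded, since $v$ is bounded. Let $\psi'$ be the correction with parameters $-A/T$, $-B/T$ and $-w$. After applying it to $\tilde\Lambda$, all but $o(T^k)$ points with $|y|\le(1+c_0)T$ have a partner at $d_T$-distance $o(1)$.

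\emph{Step 4: the distinguished points.} The distance $d_T(x_i,\psi'\psi x_i')$ is bounded. Let $(\dot\gamma,\dot y)$ be the corresponding limit. Take $u$ in the flat of $x_i$, with $u/T$ near $\bar u\in\cD$, and remove $x_i$ and $x_i'$. By (ii), the first configuration seen from $u$ has limit law $\bQ_{x_i}$. The second, corrected, has limit law $\bQ_{x_i}$ translated by $\dot y+\bar u\dot\gamma$. The $o(T^k)$ exceptional points contribute nothing to the limit at times different from that of $x_i$, as in \eqref{eq:avg}. So the first limit configuration is contained in the second. They have the same intensity, so they are equal. Since $\bQ_{x_i}$ has no period, $\dot y+\bar u\dot\gamma=0$ on an open subset of the flat. Hence $\dot\gamma=0$ and $\dot y=0$.

So the two elements are $((1+c_0)T,\psi'\psi)$-matched far enough along the sequence, which is the desired contradiction.
\end{proof}

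\begin{proof}[Proof of Proposition~\ref{prop:proj}]
Fix a large $T_1$ and put $T_j=(1+c_0)^{j-1}T_1$. Elements close enough to the given one are $(T_1,\mathrm{id})$-matched with it. Apply Lemma~\ref{lem:step} repeatedly. After $j$ steps the accumulated correction has $|A|+|B|\le C\sum_i1/T_i\le C/T_1$ and $|w|\le Cj$. So the hypothesis $|\psi|_{T_j}\le\delta$ persists. The matrices $e^B$ converge, and the corrected marks of the $x_i'$ are within $\kappa/T_j$ of the marks of the $x_i$. The limit is the required linear map.
\end{proof}

\subsection{Identification of the limit}\label{sec:end}

We can now contradict the assumption made in Section~\ref{sec:pred}. Suppose that marks $\gamma^1,\dots,\gamma^n$ form a basis, which happens on a set of positive $m^{\otimes n}$-measure. Let $\lambda_1,\dots,\lambda_n$ be the coordinates in this basis. The time is determined by the line through $\gamma$ and has no atoms. So for some $i,j$ the distribution of $\lambda_i/\lambda_j$ on $\{\lambda_i\lambda_j\ne0\}$ is not purely atomic. Fix $i,j$ that work for a set of bases of positive measure, and consider the cross-ratio
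\[
\mathrm{cr}(\gamma^1,\dots,\gamma^{n+2})=\frac{\lambda_i(\gamma^{n+1})\,\lambda_j(\gamma^{n+2})}{\lambda_j(\gamma^{n+1})\,\lambda_i(\gamma^{n+2})}.
\]
Its distribution under $m^{\otimes(n+2)}$ is not purely atomic.

The cross-ratio is unchanged by invertible linear maps and by rescaling each vector. By Proposition~\ref{prop:proj} it is locally constant on each set $\cC$, where defined. Hence there is a fixed countable set that almost surely contains the cross-ratios of all tuples of points of $K$.

On the other hand, restrict $K$ to $y_2,\dots,y_k\in[0,1]$ and regard these coordinates as marks. The law is invariant under all shears
\[
y_1\mapsto y_1+v\cdot\gamma+c_2y_2+c_3y_3 .
\]
This group contains $H_1$, so it is ergodic. Apply Lemma~\ref{lem:trans} with $l=1$ and the vectors $(\gamma,y_2,y_3)\in\R^{n+2}$. When $\gamma^1,\dots,\gamma^n$ form a basis, the $n+2$ vectors are independent for almost all values of the coordinates $y_2,y_3$. So on this set the moment measure of the marks is $m^{\otimes(n+2)}$. Some tuple therefore has its cross-ratio outside the countable set with positive probability. This contradiction shows that $\Pi$ is Poisson.

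\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have shown that $\Pi_N$ converges to the Poisson process when $L$ is random. Let $\bP_*$ be a subsequential limit for $L=\Z^k$. Since $\Pi_N(gL,gP)=g\Pi_N(L,P)$, the Poisson law equals $\int g\bP_*\,dg$, the integral being over a fundamental domain for $\SL_k(\Z)$. Each $g\bP_*$ is invariant under translations of $y$, and the Poisson law is ergodic for these translations. So $g\bP_*$ is Poisson for almost every $g$, and therefore so is $\bP_*$.
\end{proof}

\subsection{The quenched law}

\begin{proof}[Proof of Theorem~\ref{thm:hts} and Corollary~\ref{cor:spacing}]
Let $(\omega,x)$ have law $\PP\otimes\mu$. By \eqref{eq:orbit}, the sequence $f^n_\omega(x)-z$ is Haar distributed in the compact group of polynomial sequences of degree at most $d$ in $\T^k$. So is the sequence $P(n)$ of Theorem~\ref{thm:main}. We identify them, and now write $\Pi_N$ for the process in that theorem and $\Pi$ for the Poisson process.

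Let $F$ be bounded and almost surely continuous at $\Pi$, and let $F_M$ be its average over translations of $y$ by $[0,M]^k$. Given $\omega$, the law of $\Pi_N$ is invariant under these translations, because $x$ is uniform. Hence
\[
\limsup_{N\to\infty}\big\|\E[F(\Pi_N)\mid\omega]-\E F(\Pi)\big\|_1\le\big\|F_M(\Pi)-\E F(\Pi)\big\|_1 ,
\]
and the right side tends to $0$ as $M\to\infty$.

Take $N=r^{-k}$. The visits to $B_r$ correspond to the points of $\Pi_N$ with $|y|<1$, and $n\mu(B_r)$ is $n/N$ times the volume of the unit ball. Taking for $F$ the indicator of the prescribed counts proves Theorem~\ref{thm:hts}.

For Corollary~\ref{cor:spacing}, let $F$ count the points in $(0,1]\times[0,1)^k$ for which no other point with time in $(0,1]$ has its position in the ball of volume $t$ around $y$. For large $N$, the conditional expectation $\E[F(\Pi_N)\mid\omega]$ is almost surely the proportion in the corollary, and $\E F(\Pi)=e^{-t}$. The variables $F(\Pi_N)$ are bounded in $L^2$, so the argument applies after truncation.
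\end{proof}

\end{document}
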